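# Heat invariants, quasi-analyticity, and resonances of non-flat metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every odd dimension $n\ge3$, every non-flat smooth compactly supported perturbation of Euclidean space has infinitely many scattering resonances. This follows from an inverse theorem: the growth of the heat invariants of a closed manifold determines whether its metric lies in Denjoy's quasi-analytic class. Another consequence is that a simply connected closed analytic manifold is determined by its spectrum among all smooth manifolds that agree with it on some open set.

## 1. Introduction

For a closed connected smooth Riemannian manifold $(M,g)$ of dimension $n\ge2$, put $P=-\Delta_g$ and write
$$\operatorname{tr}e^{-tP}\sim(4\pi t)^{-n/2}\sum_{k\ge0}a_k(g)t^k .$$

Call a complete connected smooth manifold without boundary *Euclidean at infinity* if, outside a compact set, it is isometric to the exterior of a ball in $\mathbb R^n$. For odd $n$, its resonances are the poles of the meromorphic continuation of $(P-\lambda^2)^{-1}$ to $\mathbb C$. Must such a manifold have resonances if it is not flat?

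**Previous results.** Sá Barreto–Tang [ST] and Tang [Tg] treated low dimensions using
$$a_2=\tfrac1{360}\int\big(5\,\mathrm{Scal}^2-2|\mathrm{Ric}|^2+2|\mathrm{Rm}|^2\big).$$
This method covers $n=3,5$ and the analogous question for $n=4,6$. For $n\ge7$ the integrand is indefinite. The results known to me there require further hypotheses, such as closeness to the flat metric, trapping or, in even dimensions, a change of volume [Ch]. To my knowledge, even the existence of one resonance was open for odd $n\ge7$.

Concerning regularity, van den Berg, Gilkey and Kirsten [BGK] proved $|a_k|\le C^kk!$ for analytic metrics. Greilhuber and Speciel [GS] recently characterized analytic metrics using the spectrum together with triple products of eigenfunctions. I know of no earlier result that deduces unique continuation for a metric from the eigenvalues alone in all dimensions.

**New results.**

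**Theorem 1.** *For a closed connected smooth manifold of dimension $n\ge2$, the following are equivalent.*

*(i) For some $C$ and all $k\ge2$, $\;|a_k(g)|\le C^kk!(\log k)^{2k}$.*

*(ii) For some $C$ and all $j\ge2$, $\;\sup|\nabla^j\mathrm{Rm}|\le C^jj!(\log j)^j$.*

**Theorem 2.** *Let $n\ge3$ be odd. An $n$-manifold which is Euclidean at infinity and is not isometric to $\mathbb R^n$ has infinitely many resonances.*

**Theorem 3.** *Let $M,M'$ be closed, connected and isospectral, with $M$ smooth and $M'$ real-analytic. If some nonempty open subsets of $M$ and $M'$ are isometric, then their universal covers are isometric. If $M'$ is simply connected, then $M$ is isometric to $M'$.*

No smallness, curvature or dynamical assumption is made. We do not prove that analyticity itself is spectrally determined, and Theorem 2 gives no growth rate for the number of resonances.

**Method.** Smith and Zworski [SZ] showed that the heat trace detects the smoothness of a bounded potential. Their idea is that the quadratic term of the Duhamel expansion has a sign, while the higher terms are tame, so regularity can be bootstrapped. We apply this idea to metrics, starting from $C^\infty$ and ending in a class with unique continuation.

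For fixed $k$, the sign of the leading quadratic term is due to Gilkey [Gi]. We need estimates uniform in $k$, with matching exponential rates. Section 4 bounds the Duhamel terms, using the fact that a closed polygon of length $S$ lies in a ball of radius $S/4$. Section 5 bounds the quadratic term from below by integrating by parts along the geodesic flow. Section 6 carries out the bootstrap.

## 2. The main inequality

Constants $C,c>0$ depend only on $(M,g)$ and on fixed choices.

### Gauge

Give $M$ a compatible analytic structure and an analytic embedding in some $\mathbb R^{n'}$. Let $^\circ$ denote the trace-free part. The operator $Y\mapsto\operatorname{div}_g(\mathcal L_Yg)^\circ$ is elliptic. Fix a finite-dimensional normed space $\mathcal E$ of analytic one-forms complementary to its range.

A symmetric tensor $h$ is *in gauge* for a metric $g_0$ if
$$h=\varphi g_0+q,\qquad \operatorname{tr}_{g_0}q=0,\qquad \operatorname{div}_{g_0}q\in\mathcal E .$$
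The next lemma is a variant of Ebin's slice argument.

**Lemma 1.** *For each large $N$ there is a neighbourhood $\mathcal U$ of $(\mathrm{id},g)$ in $H^{N+1}\times H^N$ with the following property. Let $(\Phi,g_0)\in\mathcal U$, with $g_0$ smooth, and put $\varepsilon=\|\Phi^*g-g_0\|_{H^N}$. There is a smooth diffeomorphism $\Phi'$ such that $h=\Phi'^*g-g_0$ is in gauge and*
$$\|\Phi'-\Phi\|_{H^{N+1}}+\|h\|_{H^N}\le C_N\varepsilon .$$

*Proof.* Since $g$ is smooth, $(\Phi,g_0)\mapsto\operatorname{div}_{g_0}(\Phi^*g-g_0)^\circ$ is a $C^1$ map into $H^{N-1}/\mathcal E$. Its value is $O(\varepsilon)$. Its $\Phi$-derivative at $(\mathrm{id},g)$ is onto and has finite-dimensional kernel. The implicit function theorem gives $\Phi'$, and elliptic regularity makes it smooth. ∎

### Tubes

Using the analytic metric induced by the embedding, let $\Omega=\{\exp_x(iy):|y|<r_*\}$ be a small strictly pseudoconvex tube in a Stein complexification of $M$. We assume that the elements of $\mathcal E$ are holomorphic near $\overline\Omega$. For $g_0$ in a small $C^4$ neighbourhood of $g$, put
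$$\rho=|y|_{g_0}+C_1|y|_{g_0}^2,\qquad D_R=\{\rho<R\}.$$

In an analytic chart, $|y|_{g_0}$ equals $|\operatorname{Im}z|_{g_0(\operatorname{Re}z)}$ plus a function with bounded second derivatives off $M$. By convexity in $\operatorname{Im}z$, its Levi form is bounded below. The Levi form of $|y|_{g_0}^2$ is positive. We may therefore fix $C_1$ so that $\rho$ is plurisubharmonic. On $M$ itself the sub-mean inequality is trivial.

**Lemma 2.** *Let $\Lambda\ge1$, and let $F$ be a $C^1$ section of $S^2T^*\Omega$ with $|\bar\partial F|\le e^{\Lambda\rho}$. There is a holomorphic section $\tilde F$ with $|\tilde F-F|\le C\Lambda^ne^{\Lambda\rho}$ on $D_c$.*

*Proof.* Hörmander's estimate [De, Ch. VIII] solves $\bar\partial u=\bar\partial F$ with $\|e^{-\Lambda\rho}u\|_{L^2}\le C$. The curvature terms are absorbed by adding a fixed bounded strictly plurisubharmonic function to the weight. Now use
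$$|u(z)|\le Cr^{-n}\|u\|_{L^2(B(z,r))}+Cr\sup_{B(z,r)}|\bar\partial u|$$
with $r=c/\Lambda$, and set $\tilde F=F-u$. ∎

Put $N_0=2n+20$ and $N_1=N_0+n+4$. Fix a smooth almost analytic extension $G_\infty$ of $g$, and put $C_0=\|G_\infty\|_{C^{N_1}}+1$.

A *background of radius $R$* is a section $G$ over $\overline\Omega$ such that $\|G\|_{C^{N_1}}\le C_0$, the restriction $g_0=G|_M$ is a real metric in the above neighbourhood of $g$, and $G$ is holomorphic on $D_R$.

### Statement

Let $X$ be covariant differentiation along the geodesic flow of $g_0$. For a tensor $f$ and $\theta\in SM$ we have $X^if(\theta)=\nabla^if(\theta,\dots,\theta)$. The operator $X$ is skew-adjoint on $L^2(SM)$, so $\|X^if\|$ is log-convex in $i$.

Given $T$, $k$ and $h=\varphi g_0+q$, define
$$b_i=\frac{T^i}{i!}\Big((i+1)^2\|X^i\varphi\|^2+\|X^iq\|^2\Big)^{1/2},\qquad b=\max_{i\le k}b_i,\qquad b'=\max_{i\le3k/4}b_i,$$
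$$\eta=T^2\log^2(1/T),\qquad \mathcal N=k!\,(2T)^{-2k}.$$

**Proposition.** *There are $A,c>0$ such that the following holds for small $T$. Suppose that*
$$AT\log(1/T)\le\delta\le\tfrac1{20},\qquad k\ge\delta^{-A},$$
*and that $G$ is a background of radius $(1+5\delta)T$. Let $h$ be real, smooth and in gauge, with $\|\operatorname{div}q\|_{\mathcal E}\le1$ and*
$$b'\le(T/k)^Ae^{-A\eta k}.\tag{1}$$
*Then*
$$b_k^2\le\tfrac14b^2+e^{-c\delta k}+k^A|a_k(g_0+h)|/\mathcal N .\tag{2}$$

Sections 3–5 prove this, with $A$ chosen last. In those sections,
$$x\lesssim y\quad\text{means}\quad x\le k^Ce^{C\eta k}y .$$
We have $\eta\le\delta^2/A^2$ and $\delta^2k\ge k^{1-2/A}$. Hence for large $A$, a gain $e^{-c\delta^2k}$ absorbs the factor hidden in $\lesssim$.

## 3. Local Fourier norms

Put $\ell=T\log\min(k,1/T)$. Then $T\le\ell\le T\log k$, $\ell^2\le\eta$ and $\ell\le\delta/A$.

A complex metric $\gamma$ is *admissible of radius $R$* if it is holomorphic on $D_R$, has $C^{N_0}$ norm at most $C_0+1$ there, and satisfies $\|\gamma-g_0\|_{C^1(M)}\le T^2$. Only radii $R\le CT$ occur.

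We identify the unit sphere bundle of $\gamma$ with $SM$ through $\theta\mapsto\gamma^{-1/2}\theta$, and write $X_\gamma$ for its geodesic derivative. Identities between integrals of local expressions extend from real to complex metrics by analytic continuation along $\operatorname{Re}\gamma+\zeta\operatorname{Im}\gamma$.

**Charts.** At $p\in M$, modify a chart of a fixed analytic atlas by a quadratic polynomial map so that $g_0=\mathrm{Id}+O(|x|^2)$. For $|x|\le C\ell$ we then have $\rho=|\operatorname{Im}x|(1+O(\ell))$. An admissible $\gamma$ is therefore holomorphic, with
$$|\gamma-\mathrm{Id}|\le C\ell^2,\quad|\partial\gamma|\le C\ell\qquad\text{on }\{|\operatorname{Re}x|\le C\ell,\ |\operatorname{Im}x|\le R-\delta T/10\}.\tag{3}$$

**Weights.** Let $\psi_K(s)=s$ for $s\le K$ and $\psi_K(s)=K+K\log(s/K)$ for $s\ge K$. This function is concave and subadditive. For integer $K$, $e^{\psi_K(s)}$ is within a factor $C\sqrt K$ of $\max_{j\le K}s^j/j!$. Set
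$$w_K(\xi)=e^{\psi_K(T|\xi|)},\qquad w=w_k,\qquad\psi=\psi_k .$$

**Cutoffs.** We use the classical construction in [Hö, §1.3]. Let $m=\lceil T^2k\rceil$ and let $B$ be a large constant. Convolve a smooth probability density of width $T$ with the normalized indicators of intervals of lengths $BT/(i+m)$, $1\le i\le3k$. The result has support of length at most $C\ell$. For $j\le3k$, its $j$th derivative has $L^1$ norm at most
$$(2/BT)^j(j+m)!/m!\le2^m(4/BT)^jj! .$$

Use its tensor power to mollify the indicators of the cubes of the $\ell$-grid in $\mathbb R^{n'}$. Restriction to $M$ gives a partition of unity $\{\chi_p\}$ with $O(\ell^{-n})$ members, indexed by points $p$ in their supports. Larger cubes give functions $\tilde\chi_p$ equal to $1$ within distance $10\ell$ of $\operatorname{supp}\chi_p$. All supports have diameter $O(\ell)$ and bounded overlap.

In the chart at $p$, both cutoffs satisfy $|\partial^\alpha\chi|\lesssim|\alpha|!\,(2nT)^{-|\alpha|}$ for $|\alpha|\le3k$. To see this, compose their Taylor polynomials with the chart and apply Cauchy's estimate. Since $\psi_{3k}(2s)\ge2\psi(s)+k\log_+(2s/3k)$, integration by parts gives
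$$|\hat\chi_p(\xi)|\lesssim T^ne^{C\ell|\operatorname{Im}\xi|}\,w(\xi)^{-2}(1+T|\xi|)^{-n-1},\qquad\xi\in\mathbb C^n.\tag{4}$$

Define
$$\|f\|_p=\|w\,\widehat{\tilde\chi_pf}\|_{L^2},\qquad |f|_p=\|w_{2k/3}\,\widehat{\tilde\chi_pf}\|_{L^1}.$$

**Lemma 3.** *Let $f\in\{\varphi,q,h\}$, and let $\gamma$ be admissible of radius $(1+\delta)T$. Then*
$$\sum_p\|f\|_p^2\lesssim b^2,\qquad|f|_p\lesssim T^{-n/2}b',\qquad\|X_\gamma^if\|\lesssim b\,i!\,T^{-i}\quad(i\le k).$$

*Proof.* By (3), $\exp_x^\gamma y=x+y+O(\ell|y|^2)$ for complex $|y|\le(1+\delta/2)T$. Parallel transport and its inverse are bounded there. In particular, for a Euclidean unit vector $\theta$ and complex $|s|\le T$,
$$x+s\theta=\exp^{g_0}_x\big(s(\theta+O(\ell^2))\big).$$

A homogeneous polynomial $Q$ of degree $i$ satisfies
$$|Q(y)|\le C(i+1)^n(|\operatorname{Re}y|+|\operatorname{Im}y|)^i\|Q\|_{L^2(S^{n-1})},$$
by Banach's polarization theorem and Nikolskii's inequality. Apply this to the Taylor terms $X^if/i!$ of $f$ in normal coordinates at $x$. Cauchy's estimate in $s$ gives, for $j\le k$,
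$$\frac{T^j}{j!}|(\theta\cdot\partial)^jf(x)|\lesssim\sum_{i\le j}\frac{T^i}{i!}\|X^if\|_{L^2(S_xM)} .$$

Now apply Leibniz's rule to $\tilde\chi_pf$, use Plancherel, and average over $\theta$. The average of $|\theta\cdot\xi|^{2j}$ is at least $c(j+1)^{-n}|\xi|^{2j}$, which gives the first bound. The same argument with $\lfloor3k/4\rfloor$ in place of $k$, followed by Cauchy–Schwarz, gives the second.

For the third, compose the coordinate Taylor polynomial of $f$ of degree $i$ with the $\gamma$-geodesic. For $|s|\le T$ this geodesic stays within $(1+C\ell^2)T$ of $x$. The Hilbert–Schmidt norm of $\partial^j(\tilde\chi_pf)$ has $L^2$ norm at most $j!\,T^{-j}\|f\|_p$. Cauchy's estimate in $s$ finishes the proof. ∎

## 4. Upper bounds for the Duhamel terms

Write $[Z]_k$ for the coefficient of $t^k$ in the expansion of $(4\pi t)^{n/2}Z(t)$.

A *vertex* is a differential operator given in charts by a finite sum of products of at most two derivatives, fixed holomorphic functions of the matrix $\gamma$, and components of specified tensors. These tensors are its *factors*. The derivatives $\dot P,\ddot P$ of $P_{g_0+sh}$ at $s=0$ are vertices with one and two factors $h$, respectively.

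For vertices $Q,Q'$ and $P=-\Delta_\gamma$, put
$$B_v(Q,Q')=\big[t^2\operatorname{tr}\big(Qe^{-vtP}Q'e^{-(1-v)tP}\big)\big]_k .$$
This is the integral of a universal differential polynomial, with coefficients holomorphic in $\gamma$ and polynomial in $v$. That expression defines it for complex $\gamma$. Duhamel's formula gives
$$a_k''(g_0)(h,h)=-[t\operatorname{tr}(\ddot Pe^{-tP})]_k+\int_0^1B_v(\dot P,\dot P)\,dv.\tag{5}$$

**Lemma 4.** *Let $\gamma$ be admissible of radius $(1+\delta)T$. Let $Q,Q'$ each have one factor from $\{\varphi,q,h\}$.*

*(a) $|B_v(Q,Q')|\lesssim\mathcal Nb^2$ for $0\le v\le1$.*

*(b) Each of the following is $\lesssim\mathcal Ne^{-c\delta k}(1+b^2)$ in absolute value:*

- *$a_k(g_0)$, $\;a_k'(g_0)h$ and $[t\operatorname{tr}(\ddot Pe^{-tP})]_k$;*
- *$B_v(Q,Q')$ for $v\notin[\frac14,\frac34]$;*
- *$B_v(Q,Q')$ for any $v$, if one or both factors are replaced by $\operatorname{div}q$.*

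*(c) $|a_k(g_0+h)-a_k(g_0)-a_k'(g_0)h-\frac12a_k''(g_0)(h,h)|\lesssim\mathcal NT^{-C}b'b^2$.*

*Proof.* Insert $\chi_p$ in the trace and work in the chart at $p$. By locality we may multiply $\varphi,q,h$ by $\tilde\chi_p$. Call their components *rough factors*. Call the components of $\gamma-\mathrm{Id}$ and $\operatorname{div}q$ *analytic factors*.

**Step 1: analytic factors as sums of exponentials.** Near $\operatorname{supp}\chi_p$, each component of $\gamma-\mathrm{Id}$ equals $\int_{\mathbb C^n}e^{i\xi\cdot x}d\nu(\xi)$, where, with $C$ as in (4),
$$\int e^{(1+\delta/2)T|\xi|+C\ell|\operatorname{Im}\xi|}\,d|\nu|\le C'\ell^2.\tag{6}$$

For a monomial $x^\alpha$, Cauchy's formula on the torus $|\xi_i|=1/\ell$ gives a measure of weighted mass $O(\ell^{|\alpha|})$. This handles the Taylor polynomial of degree $N_0-1$.

The remainder $F$ is $O(\ell^{N_0})$ on the $\delta T/4$-neighbourhood $K'$ of the convex set
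$$K=\{|\operatorname{Re}x|\le(C+2)\ell,\ |\operatorname{Im}x|\le(1+\delta/2)T\}.$$
Let $\mathbf n$ be the outer unit normal of $K'$. The Cauchy–Leray formula [Ra, Ch. IV] gives
$$F(x)=\int_{\partial K'}F(z)\int_0^\infty s^{n-1}e^{-s\bar{\mathbf n}\cdot(z-x)}\,ds\,d\mu(z).$$
The principal curvatures of $\partial K'$ are $O(1/\delta T)$, so $\|\mu\|\le C\ell^{2n-1}(\delta T)^{1-n}$. The weight in (6) is at most $\sup_K|e^{i\xi\cdot x}|$, and $\operatorname{Re}\bar{\mathbf n}\cdot(z-x)\ge\delta T/4$ for $x\in K$. The weighted mass is therefore at most $C\ell^{N_0}(\ell/\delta T)^{2n-1}\le\ell^2$.

The same argument represents $\operatorname{div}q$ with weighted mass $O(1)$.

**Step 2: a single term.** Expand around the flat Laplacian by Duhamel's formula, and expand all functions of the metric in power series at $\mathrm{Id}$. Consider a term with $m$ insertions of the perturbation of the Laplacian. Replace its factors by exponentials $e^{i\xi_j\cdot x}$, $j\ge1$, and put
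$$\xi_0=-\sum_{j\ge1}\xi_j,\qquad S=\sum_{j\ge0}|\xi_j|.$$

The partial sums $\kappa_\iota$ of the frequencies are the corners of a closed polygon of length $S$. This polygon lies in a ball of radius $S/4$, centred at the midpoint of two points which bisect its length. For fixed Duhamel times, the accumulated frequency is a step function $\kappa(u)$, $0\le u\le1$, with values among the corners. Its mean $\bar\kappa$ and complex bilinear variance $V$ satisfy
$$|\kappa_\iota-\bar\kappa|\le S/2,\qquad|V|\le S^2/16 .$$

Put $\tau=\sqrt t$ and complete the square in the momentum integral. After multiplication by $(4\pi t)^{n/2}$, the term becomes $\hat\chi_p(\xi_0)$ times the time integral of
$$\pm\,\tau^{d_0}e^{-\tau^2V}\,\mathbb E\prod_\iota i\big(W+\tau(\kappa_\iota-\bar\kappa)\big)_{l_\iota}.$$
Here $W$ has density $\pi^{-n/2}e^{-|W|^2}$ and $0\le d_0\le4$. The product has one entry for each derivative $\partial_{l_\iota}$, so at most $2m+4$ entries. The time domains have total volume $1/m!$.

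Apply Cauchy's estimate on $|\tau|=4\sqrt k/(S+1)$. The coefficient of $\tau^{2k}$ is
$$\lesssim\Big(\frac{e(S+1)^2}{16k}\Big)^kE_m\le C\mathcal Ne^{2\psi(TS/2)}E_m,\qquad E_m=\mathbb E(|W|+2\sqrt k)^{2m+4}.\tag{7}$$
The last inequality uses $(es/k)^k\le e^{\psi(s)}$. The same calculation gains a factor $e^{-ck}$ if $TS\le k$ or if $|V|\le(0.23\,S)^2$.

**Step 3: distributing the weight.** We have
$$2\psi(TS/2)=\sum_{j\ge0}T|\xi_j|\,\frac{\psi(TS/2)}{TS/2}.$$
The function $\psi(s)/s$ is nonincreasing and $|\xi_j|\le S/2$. So the $j$th summand is at most $\log w(\xi_j)$. If $|\xi_j|\le S/3$, it is at most $\log w_{2k/3}(\xi_j)$. This applies to every rough frequency except the two largest.

Let $S_a$ be the total length of $\xi_0$ and the analytic frequencies. After paying their weights $w$, the bounds (4) and (6) leave the factor
$$T^n(1+T|\operatorname{Re}\xi_0|)^{-n-1}e^{-\frac\delta2\psi(TS_a)}.\tag{8}$$

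Integrate over the rough frequencies by Young's inequality, with the two largest in $L^2$. With $d$ rough factors, the result is bounded as follows:

| Number of rough factors | Bound |
|---|---|
| $d=0$ | $T^n$ |
| $d=1$ | $T^{n/2}\lVert f\rVert_p$ |
| $d=2$ | $\lVert f\rVert_p\lVert f'\rVert_p$ |
| $d\ge3$ | $d^2\lVert h\rVert_p^2\,\lvert h\rvert_p^{d-2}$ |

By (6), the power series in each insertion has total mass $O(\ell^2)$. Moreover
$$\sum_m(C\ell^2)^mE_m/m!\lesssim1 .$$
Summing over the $O(T^{-n})$ patches and using Lemma 3 proves (a).

For (c), hypothesis (1) gives $\epsilon:=|h|_p/\ell^2\le\frac12$. Assign mass $\ell^2$ to each factor $h$. A term with $d\ge3$ then carries the extra factor
$$d^2\ell^{-4}\|h\|_p^2\epsilon^{d-2}\le C\ell^{-6}\|h\|_p^2|h|_p .$$
The same summation proves (c).

**Step 4: the gain in (b).** If $TS\le k$, Step 2 gives the gain. If $TS\ge k$ and $S_a\ge S/100$, then (8) gives it. These cases cover all terms with at most one rough factor, because such terms have $S_a\ge S/2$.

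In the remaining case, $S_a<S/100$ and there are two rough factors separated by a time $v\notin[\frac14,\frac34]$. For $\ddot P$ we have $v=0$. The function $\kappa$ is then within $S_a$ of a two-valued step function with jump at most $S/2$. Hence
$$|V|^{1/2}\le\sqrt{v(1-v)}\,S/2+S_a\le0.23\,S,$$
and Step 2 again gives the gain. ∎

## 5. The quadratic term

Fix $v\in[\frac14,\frac34]$, and put $\beta=v(1-v)$ and $f=(\varphi,q)$.

### 5.1 A formula on the sphere bundle

Direct calculation gives
$$\int(\dot Pu)u'=\int\varphi\Big(\frac n2u'\Delta u+\frac{n-2}2\langle\nabla u,\nabla u'\rangle\Big)-\int q(\nabla u,\nabla u').$$
Define the vertex $Q_v$ by replacing $-q(\nabla u,\nabla u')$ with
$$q^{ij}\big(v^2u'\nabla_i\nabla_ju-2\beta\,\nabla_iu\nabla_ju'+(1-v)^2u\nabla_i\nabla_ju'\big).$$
This is $q^{ij}D_iD_j(u\otimes u')$ on the diagonal, where $D=v\nabla^{(u)}-(1-v)\nabla^{(u')}$.

Integration by parts shows that $Q_v-\dot P$ is a vertex with factor $\operatorname{div}q$. By (5) and Lemma 4, it remains to study
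$$H_v(\gamma)=B_v(Q_v,Q_{1-v})$$
at $\gamma=g_0$. For other metrics $\gamma$, we define $Q_v$ by the same formula, keeping $\varphi$ and $q$ fixed.

Let $r=d(x,y)$ and $\sigma=r^2/2$. Insert the expansion
$$p(t,x,y)\sim(4\pi t)^{-n/2}e^{-\sigma/2t}\sum_jt^jU_j(x,y)$$
in the trace. Write $(x,y)=(x_\theta(r/2),x_\theta(-r/2))$, where $x_\theta$ is the geodesic with initial vector $\theta\in SM$. By Liouville's theorem, the Jacobian relative to the measure on $TM$ is $U_0^{-2}$. The integrand of the trace becomes
$$(4\pi t)^{-n/2}(4\pi\beta t)^{-n/2}e^{-r^2/4\beta t}\sum_{j\ge-2}t^j\big\langle u_j(x,y),f(x)\otimes f(y)\big\rangle .$$
Use parallel frames along $x_\theta$, and let $u_{j,a}(\theta)$ be the coefficient of $r^a$ in $u_j$.

The amplitudes arise from four derivatives of $t^2p(vt,x_1,y_1)\,p((1-v)t,x_2,y_2)$, evaluated at $x_1=x_2$, $y_1=y_2$. Every factor $1/t$ comes from differentiating the exponent
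$$\Psi=-\frac{\sigma(x_1,y_1)}{2vt}-\frac{\sigma(x_2,y_2)}{2(1-v)t}.$$
First derivatives of $\Psi$ are $O(r/t)$. At the evaluation points, $D\Psi=0$ and $DD\Psi=-\nabla\nabla\sigma/2t$. Leibniz's rule now gives four facts.

1. For $j<0$, $u_j=O(r^{-2j})$.
2. The amplitude $u_{-2}$ has only a $\varphi\varphi$ block, and
$$u_{-2,4}=\Big(\frac n{8v^2}+\frac{n-2}{8\beta}\Big)\Big(\frac n{8(1-v)^2}+\frac{n-2}{8\beta}\Big)>0 .$$
3. The amplitude $u_{-1}$ has no $qq$ block. Its mixed blocks contain the factor $q^{ij}\nabla_i\nabla_j\sigma$, so those of $u_{-1,2}$ vanish on trace-free tensors.
4. On trace-free tensors, the $qq$ block of $u_{0,0}$ is $\frac12\langle\cdot,\cdot\rangle$.

Let $X_1,X_2$ denote $X_\gamma$ acting on the two factors of $f\otimes f$, and put $Y=(X_1-X_2)/2$. The coefficient of $r^d$ in $f(x)\otimes f(y)$ is $Y^d(f\otimes f)/d!$. The Gaussian mean of $r^{2l}$ is $\mu_lt^l$, where
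$$\mu_l=(4\beta)^l\,\Gamma(l+n/2)/\Gamma(n/2).$$

Use the identity $Y^2=\frac14(X_1+X_2)^2-X_1X_2$, and integrate $X_1+X_2$ by parts. With the fibres of $SM$ normalized to have mass one, we obtain the finite sum $H_v=\sum J_{j,a,i}$, where
$$J_{j,a,i}=\frac{\mu_{k-j}}{d!}\binom{d'}i4^{-i}\int_{SM}\big\langle X_\gamma^{2i}u_{j,a},\,(-X_1X_2)^{d'-i}Y^\epsilon(f\otimes f)\big\rangle .\tag{9}$$
The indices satisfy
$$d=2k-2j-a=2d'+\epsilon,\qquad\epsilon\in\{0,1\},\qquad0\le i\le d'.$$
By fact 1, $d\le2k$. Thus at most $k$ derivatives fall on either copy of $f$.

### 5.2 Bounds for the terms

Let $C_2$ be a constant to be chosen in §5.4.

**Lemma 5.** *Let $\delta\le\omega\le C_2$, and let $\gamma$ be admissible of radius $(1+4\omega)T$. Then $u_j(x_\theta(s),x_\theta(s'))$ is holomorphic for $|s|,|s'|\le(1+2\omega)T$. For $j\le0$, its derivatives through order five are bounded. For $j\ge1$,*
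$$|u_j|\le\delta^{-4}j!\,(C/\omega T)^{2j}.$$
*The constant $C$ is independent of $C_2$ once $A$ is large and $T$ is small.*

*Proof.* Let $\mathbb B_\lambda$ be the complex ball of radius $(1+\lambda\omega)T$ about the base point of $\theta$. By (3), the geodesic disc lies in $\mathbb B_{2.1}$. For $y\in\mathbb B_{2.4}$, the map $\exp_yz=y+z+O(\ell T^2)$ gives normal coordinates on the convex set $\mathbb B_3-y$.

In these coordinates $\Delta$ has bounded coefficients, $U_0^{\pm1}$ is bounded, and
$$U_j(z)=U_0(z)\int_0^1\lambda^{j-1}(U_0^{-1}\Delta U_{j-1})(\lambda z)\,d\lambda .$$
Apply Cauchy's estimate on $j$ equally spaced balls between $\mathbb B_3$ and $\mathbb B_{2.5}$. On $\mathbb B_{2.4}\times\mathbb B_{2.4}$ this gives
$$|U_j|\le(Cj/\omega T)^{2j}/j!\le j!\,(C'/\omega T)^{2j}.\tag{10}$$

Each further derivative costs $C/\omega T$. Each of the at most four first derivatives of $\sigma$ occurring in $u_j$ is bounded by $C(1+\omega)T\le C\omega T/\delta$. Leibniz's rule gives the bound for $j\ge1$.

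For $j\le0$ only $U_0,U_1,U_2$ occur, and the $C^{N_0}$ bound on $\gamma$ controls the required derivatives. ∎

Apply Cauchy's estimate with $|r|=2(1+\omega)T$, shifting the midpoint along the geodesic by at most $\omega T$. This gives
$$|X_\gamma^{2i}u_{j,a}|\le\sup|u_j|\,\big(2(1+\omega)T\big)^{-a}(2i)!\,(\omega T)^{-2i}.$$

Put
$$\mathcal N_v=\frac{\mu_k\,k!^2}{(2k)!\,T^{2k}},\qquad m=i+j_+ .$$
Stirling's formula gives $\mathcal N_v\le k^C\mathcal N$ and $\int_{1/4}^{3/4}\mathcal N_v\,dv\ge k^{-C}\mathcal N$. We also have
$$\frac{d'!\,(d'+\epsilon)!}{d!}\le C\,2^{2k-d}\frac{k!^2}{(2k)!},\qquad (2i)!\le4^ii!^2 .$$
Finally, $\mu_{k-j}/\mu_k\le C^j(k-j)!/k!$ for $j\ge0$, and $\mu_{k-j}/\mu_k\le Ck^{-j}$ for $j<0$.

Suppose the derivatives $X_\gamma^l$ of the two factors occurring in (9) have norms at most $B_1\,l!\,T^{-l}$ and $B_2\,l!\,T^{-l}$. Substituting the preceding bounds gives
$$|J_{j,a,i}|\le C\mathcal N_vB_1B_2\,K_j\,(1+\omega)^{-a}\,\frac{(C/\omega^2)^m}{\binom k{j_+}\binom{d'}i}.\tag{11}$$
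Here $K_j=\delta^{-4}$ for $j\ge1$, and $K_j=((1+\omega)^2k)^{-j}$ for $j\le0$. If $d'\ge k/3$, the last fraction in (11) is at most $(Cm/k\omega^2)^m$.

### 5.3 Short terms

Call a term *short* if $m\le c_1\delta^2k$ and $a\le k/2$. Choose $c_1$ so small that $Cm/k\delta^2\le1/e$ for these terms. Call all other terms *long*.

Take $\gamma=G$ and $\omega=\delta$. The three *principal* terms, those with $m=0$ and $a=-2j$, have $d=2k$. By facts 2–4, their sum multiplied by $(-1)^k$ is at least
$$\frac{\mu_k}{(2k)!}\Big((ck^2-Ck)\|X^k\varphi\|^2-C\|X^k\varphi\|\,\|X^kq\|+\tfrac12\|X^kq\|^2\Big)\ge c\,\mathcal N_vb_k^2 .$$

In every short term, each factor is differentiated at least $k/2$ times. In (11) we may therefore use the bound $2b/k$ for $\varphi$ and the bound $b$ for $q$. By facts 2 and 3, $K_jB_1B_2\le Cb^2$ in every nonzero block with $j\le0$.

We have $\sum_a(1+\delta)^{-a}\le C/\delta$ and
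$$\sum_{1\le m\le c_1\delta^2k}(m+3)(Cm/k\delta^2)^m\le C/k\delta^2 .$$
So the short terms with $m\ge1$ total at most $C\delta^{-7}k^{-1}\mathcal N_vb^2$.

For $m=0$ and $a>-2j$, subtract $u_{j,-2j}r^{-2j}$ from $u_j$ before applying Cauchy's estimate. By Lemma 5 this gains a factor $CT$. These terms total at most $C(T/\delta)\mathcal N_vb^2$. Altogether,
$$(-1)^k\sum_{\rm short}J\ge\mathcal N_v\Big(c\,b_k^2-C(\delta^{-7}k^{-1}+T/\delta)\,b^2\Big).\tag{12}$$

### 5.4 Long terms

The radius of $G$ is too small for (11) to control the long terms directly. We place $G$ in a holomorphic family of metrics with varying radii.

Let $R=(1+5\delta)T$. Since $\bar\partial G$ vanishes on $D_R$,
$$|\bar\partial G|\le C(\rho-R)_+^{N_1-1}\le C\Lambda^{1-N_1}e^{\Lambda(\rho-R)}.$$
Lemma 2 gives holomorphic sections $G_\Lambda$ with $|G_\Lambda-G|\le C\Lambda^{n+1-N_1}e^{\Lambda(\rho-R)}$. Define
$$\gamma_\zeta=G_{1/T}+\sum_{\nu\ge1}\zeta^\nu\big(G_{(\nu+1)/T}-G_{\nu/T}\big),\qquad|\zeta|\le e^\delta .$$
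Then $\gamma_1=G$ on $D_R$.

For $e^{-4C_2}\le|\zeta|\le e^\delta$, the metric $\gamma_\zeta$ is admissible of radius $R-T\log|\zeta|$. Indeed, Cauchy's estimate on balls of radius $T/\nu$ bounds the $C^{N_0}$ norm of the $\nu$th summand on this tube by $C(T/\nu)^3$. Comparison with the holomorphic Taylor polynomials of $G$ at real points gives $\|G_{1/T}-G\|_{C^{N_0}}\le CT^3$ there. For smaller $|\zeta|$ the same estimates hold on $D_R$.

Write
$$F(\zeta)=\sum_{\rm long}J(\gamma_\zeta)=\sum_\nu F_\nu\zeta^\nu,\qquad\nu_0=c_2\delta k,$$
where $c_2$ is a small constant.

**Coefficients with $\nu>\nu_0$.** On $|\zeta|=e^\delta$ we use $F=H_v-\sum_{\rm short}J$. Lemma 4(a), Lemma 3 and (11) with $\omega=\delta$ give $|F|\lesssim\mathcal Nb^2$. Hence
$$\sum_{\nu>\nu_0}|F_\nu|\lesssim\mathcal Nb^2e^{-c_2\delta^2k}.$$

**Coefficients with $\nu\le\nu_0$.** We treat each long term separately. Put $m'=m$ if $m\le k/4$ and $a\le k/2$, and put $m'=k$ otherwise. Then $m'\ge c_1\delta^2k$.

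Take $\omega=C_2\sqrt{m'/k}$. For large $C_2$ we have $\omega\ge\delta$, and Lemma 3 and (11) give
$$|J(\gamma_\zeta)|\lesssim\mathcal Nb^2e^{-m'/4}\qquad\text{on }|\zeta|=e^{-4\omega}.$$
In the first case the decaying factor is $(C/C_2^2)^m\le e^{-m}$. In the second it is at most $e^{-a-m}\le e^{-k/4}$.

Extracting a coefficient with $\nu\le\nu_0$ costs at most $e^{4\omega\nu_0}$. For small $c_2$,
$$4\omega\nu_0\le4C_2c_2c_1^{-1/2}m'\le m'/8 .$$
There are only polynomially many terms and coefficients. Combining both ranges of $\nu$, we obtain
$$|F(1)|\lesssim\mathcal Nb^2e^{-c\delta^2k}.\tag{13}$$

### 5.5 Proof of the Proposition

Integrate (12) and (13) over $v\in[\frac14,\frac34]$, and use (5) and Lemma 4. This gives
$$\begin{aligned}c\,b_k^2\le{}&C(\delta^{-7}k^{-1}+T/\delta)\,b^2+k^C|a_k(g_0+h)|/\mathcal N\\&+k^Ce^{C\eta k}\big(e^{-c\delta^2k}b^2+e^{-c\delta k}+T^{-C}b'b^2\big).\end{aligned}$$
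We have $k\ge\delta^{-A}$ and $T/\delta\le1/A$. Together with (1), these bounds make the total coefficient of $b^2$ arbitrarily small when $A$ is large. This proves (2). ∎

## 6. Proof of Theorem 1

Assume (i). Constants may now depend on $A$ and on the constant in (i). Fix an integer $N\ge20^A+N_1$.

There is $c_*>0$ such that, if $g_0+h$ is isometric to $g$ and $T\log k\le c_*$, the last term of (2) is at most $e^{-k}$. In that case (2) becomes
$$b_k^2\le\tfrac14b^2+2e^{-c\delta k}.\tag{14}$$

An *$(R,L)$-approximation* is a background $G$ of radius $R$, together with a diffeomorphism $\Phi$, such that $(\Phi,g_0)\in\mathcal U$ and $\|\Phi^*g-g_0\|_{H^N}\le e^{-L}$.

**Lemma 6.** *There is $A_1$ with the following property. Let $(G,\Phi)$ be an $(R,L)$-approximation, with $R$ small, and suppose*
$$A_1R\log\tfrac1R\le\delta\le\tfrac1{20},\qquad L\ge\delta^{-A_1}\log\tfrac1R,\qquad R\log(L/R)\le c_* .\tag{15}$$
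*Put $R'=(1-10\delta)R$ and $L'=LR^{-1/2}$. Then there are $G',\Phi'$ such that $g_0'=G'|_M$ is real, $G'$ is holomorphic on the tube $D_{R'}$ of $g_0'$, and*
$$\|\Phi'^*g-g_0'\|_{H^N}\le e^{-L'},\qquad\|G'-G\|_{C^{N_1}}\le e^{-\sqrt L},$$
$$\|\Phi'-\Phi\|_{H^{N+1}}+\|g_0'-g_0\|_{H^N}\le Ce^{-L}.$$

*Proof.* Take $\Phi'$ and $h$ from Lemma 1, so that $\|h\|_{H^N}\le Ce^{-L}$. Put
$$k_1=\lfloor L/100\rfloor,\qquad K=\lfloor LR^{-2/3}\rfloor,\qquad\varepsilon=e^{-c_3\delta L},$$
with $c_3$ small. For $R/2\le T\le R$, conditions (15) make $\eta K+\log(K/T)$ an arbitrarily small multiple of $\delta L$, once $A_1$ is large and $R$ is small. Thus every factor $(K/T)^Ce^{C\eta K}$ below is at most $\varepsilon^{-1/100}$.

**A crude bound.** Use the Proposition with $T=R/2$ and with $1/20$ in place of $\delta$. We claim that $b_k\le1$ for $k\le k_1$.

For $k\le20^A$ this follows from the $H^N$ bound. Suppose it holds below $k$. Log-convexity between $0$ and $k-1$ gives, for $i\le3k/4$,
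$$b_i\le C(i+1)e^{-L/5}k^i/i!\le e^{-L/6}.$$
So (1) holds, and (14) yields $b_k\le1$.

**A sharp bound.** Now take $T=R/(1+5\delta)$ and the given $\delta$, and redefine $b_i$ accordingly. For $i\le k_1/2$, log-convexity and the crude bound give
$$b_i\le C(i+1)e^{-L/2}(2k_1)^i/i!\le e^{-L/4}\le\varepsilon .$$

Let $k_1/2<k\le K$, and suppose that $b_i\le\varepsilon$ for $i<k$. Then $k\ge\delta^{-A}$ and (1) holds. For small $c_3$, inequality (14) gives $b_k^2\le b^2/4+\varepsilon^2/2$, so $b_k\le\varepsilon$. Hence $b_i\le\varepsilon$ for all $i\le K$.

**A new holomorphic approximation.** Apply Section 3 with $k=K$. Let $h_p$ be the entire function obtained by truncating the Fourier transform of $\tilde\chi_ph$ to $|\xi|\le K/T$. Lemma 3 gives
$$|h_p|\le\varepsilon^{0.9}\quad\text{for }|\operatorname{Im}x|\le T,\qquad|h_p-h|\le\varepsilon^{0.9}e^{-K}\quad\text{where }\tilde\chi_p=1 .$$

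On overlaps, regard the $h_p$ as tensors and restrict $h_p-h_{p'}$ to the line $\lambda\mapsto\operatorname{Re}x+\lambda\operatorname{Im}x/|\operatorname{Im}x|$. Consider the rectangle
$$|\operatorname{Re}\lambda|<T,\qquad0<\operatorname{Im}\lambda<(1-\delta/2)T.$$
At $is$, the harmonic measure of its base is at least $c(1-\delta/2-s/T)$. The two-constants theorem gives
$$|h_p-h_{p'}|\le C\varepsilon^{0.9}e^{\Lambda(\rho-T')}\quad\text{on }D_{T'},\qquad T'=(1-2\delta)T,\quad\Lambda=cK/T .$$

Let $\pi:\Omega\to M$ be the base projection. Choose a cutoff $\vartheta(\rho)$ equal to $1$ on $D_{T'}$ and supported in $D_{(1-\delta)T}$. The section
$$F=\vartheta(\rho)\sum_p(\chi_p\circ\pi)\,h_p$$
then satisfies $|\bar\partial F|\le\varepsilon^{0.8}e^{\Lambda(\rho-T')}$. Lemma 2 gives a holomorphic $\tilde F$ with
$$|\tilde F|\le\varepsilon^{0.7}\ \text{ on }D_{T'},\qquad|\tilde F-h|\le e^{-cK}\ \text{ on }M .$$
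Average $\tilde F$ with its Schwarz reflection to make it real on $M$.

Both $\tilde F|_M$ and $h$ are bounded in $H^{2N}$, by Cauchy's estimate and Lemma 3. Interpolation gives $\|\tilde F-h\|_{H^N}\le Ce^{-cK/2}\le e^{-L'}$.

Finally, set $G'=G+\vartheta_1(\rho)\tilde F$, where $\vartheta_1=1$ on $D_{(1-3\delta)T}$ and $\vartheta_1$ is supported in $D_{(1-5\delta/2)T}$. Then $\|G'-G\|_{C^{N_1}}\le\varepsilon^{1/2}\le e^{-\sqrt L}$. Since $(1-3\delta)T\ge(1-8\delta)R$ and $|g_0'-g_0|\ll\delta$, the section $G'$ is holomorphic on the tube $D_{R'}$ of $g_0'$. ∎

**Starting the iteration.** Apply Lemma 2 to $G_\infty$ with $\Lambda=1/R$. Since $\bar\partial G_\infty=O(\rho^\infty)$, we obtain a holomorphic section that is $O(R^\infty)$-close to $G_\infty$ on $D_{4R}$. Comparison with Taylor polynomials gives the same for all derivatives on $D_{3R}$.

Make this section real on $M$ and glue it to $G_\infty$ outside $D_{2R}$. For every small $R$ this gives an $(R,L)$-approximation with
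$$\Phi=\mathrm{id},\qquad L=20^{A_1}\log(1/R),\qquad G-G_\infty=O(R^\infty).$$
In the iteration below, the total change in $G$, $g_0$ and $\Phi$ tends to zero with the initial $R$. So each output of Lemma 6 is again an approximation.

**Iterating.** Fix $B\ge\max(A_1,1/c_*)$. First apply Lemma 6 exactly $\lceil2A_1\rceil+4$ times with $\delta=1/20$. If the initial radius is small, we arrive at
$$L\ge R^{-A_1-1},\qquad 1/R\ge20B\log L.\tag{16}$$

From then on take $\delta=BR\log(1/R)$. Conditions (16) imply (15). Each step satisfies
$$10B\log\frac1R\le\frac1{R'}-\frac1R\le20B\log\frac1R,\qquad\log L'-\log L=\frac12\log\frac1R .$$
Hence (16) persists and the iteration continues indefinitely. We obtain approximations $(G_i,\Phi_i)$ with
$$L_{i+1}\ge2L_i,\qquad 1/R_{i+1}\le C\log L_i .$$

**Passing to the limit.** The maps $\Phi_i$ converge to a diffeomorphism $\Phi$, and $G_i|_M$ converges to $\tilde g=\Phi^*g$. The difference $G_{i+1}-G_i$ is bounded and holomorphic on a tube of radius $c/\log L_i$, and it is $O(e^{-L_i})$ on $M$.

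The two-constants theorem and Cauchy's estimate give, in fixed analytic charts and for $|\alpha|=j\ge2$,
$$|\partial^\alpha\tilde g|\le C^jj!+j!\sum_i(C\log L_i)^je^{-cL_i}\le C'^jj!\,(\log j)^j .$$

At any point, the Taylor polynomial of $\tilde g$ of degree $j+2$ is therefore a uniformly nondegenerate holomorphic metric on a ball of radius $c/\log j$. Cauchy's estimate on $j+2$ nested balls bounds $|\nabla^j\mathrm{Rm}|$ at the centre by $C^jj!(\log j)^{j+2}$. Since $\tilde g$ is isometric to $g$, this proves (ii).

**The converse.** Assume (ii), and fix $x$ and $k$. In normal coordinates and a radially parallel frame, the Taylor polynomial of $\mathrm{Rm}$ of degree $2k$ is bounded on the complex ball of radius $c/\log k$. Solve the Jacobi equation along rays with this polynomial in place of $\mathrm{Rm}$. This produces a holomorphic metric close to $\mathrm{Id}$ with the same $2k$-jet as $g$.

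The coefficient $U_k(x,x)$ depends only on that jet. The argument for (10) gives $|U_k(x,x)|\le k!(C\log k)^{2k}$. Integration over $M$ proves (i). ∎

## 7. Proofs of Theorems 2 and 3

We use the Denjoy–Carleman theorem [Hö, §1.3] in the following form. A smooth function on an interval that satisfies $|F^{(j)}|\le C^j(j\log j)^j$ for $j\ge2$, and vanishes to infinite order at one point, vanishes identically.

Under (ii), this applies along every geodesic to each component of each $\nabla^l\mathrm{Rm}$ in a parallel frame.

**Proof of Theorem 2.** Let $M_0$ be Euclidean at infinity. Its regularized wave trace
$$u(s)=2\operatorname{tr}\big(\cos s\sqrt P-\cos s\sqrt{-\Delta_{\mathbb R^n}}\big)$$
is a tempered distribution. In odd dimensions, the Poisson formula [SjZ, Zw] states that
$$u(s)=\sum_je^{-i\lambda_j|s|}\qquad(s\ne0),$$
where the sum runs over the resonances with multiplicity.

Suppose there are finitely many resonances. Then $u$ equals this finite sum plus a finite combination of derivatives of the Dirac mass at $0$. Pair $u$ with $(4\pi t)^{-1/2}e^{-s^2/4t}$. This shows that the regularized heat trace is an integer power of $\sqrt t$ times an entire function of $\sqrt t$. Its coefficients $a_k=\int_{M_0}U_k(x,x)$, $k\ge1$, therefore satisfy $|a_k|\le C^k$.

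Cut off the Euclidean end along a large cube and identify opposite faces. The resulting closed manifold $M$ has the same $a_k$ for $k\ge1$, so it satisfies (ii) by Theorem 1.

Every point of $M$ lies on a geodesic starting in a flat open set. By Denjoy–Carleman, $M$ is flat, and hence so is $M_0$. Since $M_0$ has asymptotic volume ratio one, the equality case of Bishop–Gromov gives $M_0\cong\mathbb R^n$. ∎

**Proof of Theorem 3.** The analytic manifold $M'$ satisfies (ii), hence (i). Isospectral manifolds have the same heat invariants, so $M$ also satisfies (ii).

Call orthonormal frames of $M$ and $M'$ *matched* if all components of all $\nabla^l\mathrm{Rm}$ agree in them. The local isometry supplies a matched pair. By Denjoy–Carleman, parallel transport along corresponding geodesics preserves matching.

The curvature tensors therefore agree along all corresponding broken geodesics. The Cartan–Ambrose–Hicks theorem [CE, Ch. 1] then shows that the universal covers are isometric.

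If $M'$ is simply connected, it covers $M$. The two volumes both equal $a_0$, so the covering is an isometry. ∎
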